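# The analogue of Serre's problem for all higher K-groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $R$ be a noetherian ring. We prove that the unstable K-groups and the homology of the linear groups of $R[x_1,\dots,x_d]$ stabilise, in every degree, in a range independent of $d$. In particular, if $R$ is a field or a Dedekind domain, then $K_{i,n}(R[x_1,\dots,x_d])=K_i(R)$ for $n\ge i+3$, and $H_i(SL_n(R[x_1,\dots,x_d]))=H_i(SL_n(R))$ for $n\ge 2i+1$, $i\ge2$. The statement on K-groups is due to Suslin for $i=1$ and to Tulenbaev for $i=2$.

## 1. Introduction

Rings are commutative. Throughout, $R\neq0$ is a noetherian ring of finite Krull dimension, and
$$A=R[x_1,\dots,x_d],\qquad e=\max(2,\dim R).$$

A *triangular subgroup* of $GL_n(A)$ is a conjugate of the upper unitriangular group by a permutation matrix. *Volodin's complex* $V_n(A)$ has vertex set $GL_n(A)$, and its simplices are the finite subsets of left cosets of triangular subgroups. The unstable K-groups are
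$$K_{i,n}(A)=\pi_{i-1}V_n(A),\qquad i\ge1.$$
For $n\ge3$ one has $K_{1,n}=GL_n/E_n$ and $K_{2,n}=\ker(St_n\to E_n)$. For $n=\infty$ one obtains Quillen's $K_i$.

### Previous results

The Quillen–Suslin theorem says that projective modules over $k[x_1,\dots,x_d]$, $k$ a field, are free, however small their rank is compared with $d$. The $K_i$-analogue of Serre's problem asks whether $K_{i,n}$ is likewise insensitive to $d$.

* **Degree 1.** Suslin [S77] proved that $K_{1,n}(A)=K_1(A)$ for $n\ge\max(3,\dim R+2)$.
* **Degree 2.** Tulenbaev [T, Theorem 5.3] proved that $K_{2,n}(A)\to K_2(A)$ is onto for $n\ge e+2$ and bijective for $n\ge e+3$. His proof combines a local-global principle with a Horrocks theorem for Steinberg groups. Lavrenov and Sinchuk [LS17] extended the local-global principle to all simply-laced root systems of rank at least 3. This led to $K_2$-analogues of Serre's problem for other Chevalley groups [LS20, LSV, Si, Bh]. These proofs rest on presentations of Steinberg groups and are specific to degree 2.
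* **All degrees.** The stability theorems of van der Kallen [K80] and Suslin [S82] apply to $A$, but their range grows with $d$. For example, they give $K_{i,n}(A)=K_i(A)$ for $n\ge i+\dim R+d+1$. For one variable over an infinite field, Knudson [Kn], building on work of Soulé, proved $H_*(SL_n(k[x]))=H_*(SL_n(k))$.

To my knowledge, no range independent of $d$ was known in any degree $i\ge3$, even over a field.

### New results

A *frame* in $D^n$, for a ring $D$, is a list of vectors forming a left invertible matrix. Equivalently, the maximal minors generate $D$, or the vectors are independent over every residue field. Let $U_n(D)$ be the simplicial complex whose simplices are the unordered frames.

**Theorem A.** *The complex $U_n(A)$ is $(n-e-2)$-connected.*

**Theorem B.** *For every $i\ge1$, the map $K_{i,n}(A)\to K_i(A)$ is surjective for $n\ge i+e$ and bijective for $n\ge i+e+1$.*

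**Theorem C.** *Let $G$ be $GL$, $SL$ or $E$, and let $i\ge1$. Then $H_i(G_n(A);\mathbb Z)\to H_i(G_\infty(A);\mathbb Z)$ is bijective for $n\ge\max(2i+1,\ i+e+1)$.*

**Corollary D.** *If $R$ is regular, then for every $d$*
$$K_{i,n}(R[x_1,\dots,x_d])\cong K_{i,n}(R)\cong K_i(R)\qquad\text{for } n\ge i+e+1,$$
$$H_i(G_n(R[x_1,\dots,x_d]))\cong H_i(G_n(R))\qquad\text{for } n\ge\max(2i+1,\ i+e+1).$$

For example, by [LeS], $K_{3,n}(\mathbb Z[x_1,\dots,x_d])=\mathbb Z/48$ for all $n\ge6$ and all $d$.

For $i=2$, Theorem B has exactly Tulenbaev's range. When $\dim R\ge2$, the ranges in Theorems A and B are those that [K80, S82] give for $R$ itself in terms of its dimension. Over a field, Corollary D fails for $(i,n)=(1,2)$ by [C]. The borderline case $n=i+2$ over a field holds for $i=1$ by [S77] and is not settled here for $i\ge2$. We treat only the linear groups.

### Method

Write $A=B[t]$, and let $f(t)$ be a sphere in $U_n(A)$. As in the Suslin–Vaserstein proof of Serre's conjecture (see [L]), we consider the ideal of those $r\in B$ for which $f(b)\simeq f(b')$ whenever $b\equiv b'$ modulo $r$. To show that it is the unit ideal, we build a homotopy with $b,b'$ as *variables*. Over a residue field of $B$ this is a general position problem on a plane, whatever the value of $d$. Monic polynomials let us lift its solution, and a dilation clears denominators.

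### Results used

**(F1)** If $D$ is noetherian of dimension $\delta$, then $U_n(D)$ is $(n-\delta-2)$-connected. This is [K80, Theorem 2.6] (see also [MK, Theorem 1.1]) together with Bass's bound $\operatorname{sr}D\le\delta+1$. It is stated there for the poset of ordered frames, of which the face poset of $U_n(D)$ is a retract.

**(F2)** The group $E_m(A)$ is normal in $GL_m(A)$ for $m\ge3$, and it is transitive on unimodular vectors for $m\ge\max(3,\dim R+2)$ [S77]. Hence a frame of $q$ vectors in $A^m$ extends to a basis if $m-q>e$.

**(F3)** If $D$ is noetherian and $I\subset D[z]$ is an ideal, then the ideal of leading coefficients of $I$ has height at least $\operatorname{ht}I$ [L, Chapter III, §3]. The unit ideal has height $\infty$.

**(F4)** The identifications of $K_{2,n}$ and $K_{i,\infty}$ stated above hold. The union $X_n\subset BE_n$ of the classifying spaces of the triangular subgroups satisfies $\tilde H_j(X_n)=0$ for $n\ge2j+1$, over any ring [S81, S82]; see also [Be, §5.1].

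**(F5)** For $n\ge4$ the group $K_{2,n}$ is central in $St_n$, hence abelian [K77].

**(F6)** If $R$ is regular, then $K_i(R)\cong K_i(A)$ [Q].

## 2. Simplicial lemmas

We write $|\sigma|$ for the number of vertices of a simplex. A space is $(-1)$-connected if it is nonempty, and lower connectivity is no condition. Call a complex *$p$-good* if the link of every nonempty simplex $\sigma$ is $(p-|\sigma|)$-connected. The first two lemmas are standard.

**Lemma 2.1.** *Let $X$ be a full subcomplex of $Z$. Suppose that $X_\rho=X\cap\operatorname{Lk}_Z\rho$ is $(p-|\rho|)$-connected for every nonempty simplex $\rho$ with no vertex in $X$. Then $(Z,X)$ is $p$-connected.*

*Proof.* Build $Z$ from $X$ by attaching the contractible complexes $\rho*X_\rho$ along $\partial\rho*X_\rho$, in order of increasing $|\rho|$. Each $\partial\rho*X_\rho$ is $(p-1)$-connected. ∎

An *inflation* $\tilde X$ of $X$ is obtained by replacing each vertex by a nonempty set of copies. A set of copies is a simplex if it maps bijectively onto a simplex of $X$. Choosing one copy of each vertex embeds $X$ in $\tilde X$ as a full subcomplex. By Lemma 2.1:

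$$\text{if $X$ is $p$-good, then $(\tilde X,X)$ is $p$-connected.}\tag{2.1}$$

**Lemma 2.2.** *Let $D\ne0$ be a ring and $c\ge0$. Suppose that every frame $\sigma$ in any $D^m$ with $m-|\sigma|>c$ extends to a basis. If $U_m(D)$ is $(m-c-2)$-connected for all $m<n$, then $U_n(D)$ is $(n-c-2)$-good.*

*Proof.* Induct on $n$. Let $\sigma\neq\emptyset$ and $m=n-|\sigma|$. We must show that $\operatorname{Lk}\sigma$ is $(m-c-2)$-connected, which is vacuous for $m\le c$. For $m>c$ the link is an inflation of $U_m(D)$, which is $(m-c-2)$-connected and $(m-c-2)$-good. Apply (2.1). ∎

Following [S82], we also use coloured frames. The complex $Y_q=Y_q(D^n)$ has vertices $(j,x)$, where $j\in\{1,\dots,q\}$ is a colour and $x\in D^n$ is unimodular. Vertices span a simplex if their colours are distinct and their vectors form a frame.

**Lemma 2.3.** *If $U_n(D)$ is $p$-connected and $p$-good, then $Y_q(D^n)$ is $p$-connected for $q\ge p+2$.*

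*Proof. Step 1: for $q\geq 1$, the $(q-1)$-skeleton of $Y_{q+1}$ retracts onto $Y_q$.*

Vertices of the same colour are not adjacent. So it suffices to fix a vertex $(q+1,v)$, with link $Y'$, and to show that the inclusion of the $(q-2)$-skeleton of $Y'$ into $Y_q$ extends over the cone.

Let $\rho=\{(1,x_1),\dots,(j,x_j)\}$ be a simplex of $Y'$, where $0\le j\le q-1$, and let $Y'_\rho$ be its link in $Y'$. Put
$$c_i=v+x_1+\dots+x_{i-1}\qquad(1\le i\le j+1).$$
Let $N_\rho$ consist of the simplices of $Y_q$ with colours $>j$ that can be joined to $\{(1,z_1),\dots,(j,z_j)\}$ for every choice of $z_i\in\{x_i,c_i\}$. Thus $N_\emptyset=Y_q$.

Since $x_i=c_{i+1}-c_i$, each list $z_1,\dots,z_j,c_{j+1}$ is a basis of the span of $x_1,\dots,x_j,v$. Therefore $N_\rho$ contains $Y'_\rho$. It also contains the cone with apex $c=(j+1,c_{j+1})$ over the part of $Y'_\rho$ that avoids the colour $j+1$.

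We claim, by descending induction on $j$, that the inclusion of the $(q-j-2)$-skeleton of $Y'_\rho$ into $N_\rho$ extends over the cone. For $j=q-1$ this says that $N_\rho$ is nonempty, and indeed $c\in N_\rho$.

For smaller $j$, let $x$ be a vertex of colour $j+1$ in this skeleton. Its link $T_x$ there is the $(q-j-3)$-skeleton of $Y'_{\rho\cup x}$. By induction, $T_x\to N_{\rho\cup x}$ extends over the cone. Both contractible complexes $x*N_{\rho\cup x}$ and $c*N_{\rho\cup x}$ lie in $N_\rho$. Hence $x*T_x$ and $c*T_x$ are both homotopic to this extension, relative to $T_x$. Replacing each $x*T_x$ by $c*T_x$ moves the skeleton into the cone with apex $c$. This proves the claim, and $j=0$ gives Step 1.

*Step 2.* Let $Z$ be the complex of frames in which some of the vectors, possibly none, carry distinct colours from $\{1,\dots,q\}$. By Lemma 2.1 the pair $(Z,U_n(D))$ is $p$-connected, so $Z$ is $p$-connected.

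A sphere of dimension at most $p$ in $Y_q$ therefore contracts in a finite subcomplex of $Z$. Give the uncoloured vertices of this subcomplex distinct new colours. The sphere then contracts in some $Y_{q'}$. Since $p+1\le q-1$, repeated use of Step 1 shows that it contracts in $Y_q$. ∎

By (F1) and Lemmas 2.2 and 2.3, for every field $\kappa$,
$$Y_q(\kappa^n)\text{ is $(q-2)$-connected for } q\le n.\tag{2.2}$$

## 3. Proof of Theorem A

We induct on $n$ and, for fixed $n$, on $d$. The case $d=0$ is (F1). Let $d\ge1$, and write $A=B[t]$ with $t=x_d$. Fix a map
$$f:S^p\to U_n(A),\qquad 0\le p\le n-e-2,$$
with image in the $p$-skeleton. We must show that $f$ is null-homotopic.

For $v\in A^n$ and an element $b$ of a $B$-algebra, $v(b)$ denotes the result of substituting $b$ for $t$. For $b\in A$, the map $v\mapsto v(b)$ is a simplicial self-map of $U_n(A)$. Let $f_b$ be its composite with $f$. Then $f_t=f$, while $f_0$ factors through $U_n(B)$ and is null-homotopic by induction. So it suffices to prove $f_t\simeq f_0$. We may first compose $f$ with an automorphism of $U_n(A)$.

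### 3.1. Cylinders and fillings

Let $K\subset U_n(A)$ be a finite subcomplex containing the image of $f$. A *cylinder* over $K$ consists of a finite complex $L$, a simplicial map $h:L\to K$ that is injective on each simplex, and simplicial sections $i_0,i_1:K\to L$ of $h$, such that:

* the images of $i_0$ and $i_1$ are disjoint, and their union $\partial L$ is a full subcomplex;
* $i_0f\simeq i_1f$ in $L$.

Vertices outside $\partial L$ are called *interior*.

A cylinder exists over some $K$ of dimension at most $p+1$. Indeed, $U=U_n(A)$ is $p$-good by (F2), Lemma 2.2 and the induction on $n$. Let $\tilde U$ be the inflation with two copies of each vertex, and let $s,s':U\to\tilde U$ be the two embeddings. By (2.1), $sf\simeq s'f'$ for some $f'$. Projecting to $U$ gives $f'\simeq f$, so $sf\simeq s'f$. This homotopy can be taken inside the inflation $\tilde K$ of a finite subcomplex $K$ of dimension at most $p+1$. Glue two copies of $\tilde K$ along $s'K$ to obtain $L$.

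Fix this $K$. Every simplex $\sigma$ of $K$, or of a cylinder over $K$, satisfies
$$|\sigma|+e\le n.\tag{3.1}$$

Let $C$ be a $B$-algebra and $b_0,b_1\in C$. A *filling* of $(b_0,b_1)$ over $C$ consists of a cylinder $L$ and vectors $y_w\in C^n$, indexed by the vertices of $L$, such that:

* $y_{i_j(v)}=v(b_j)$ for every vertex $v$ of $K$ and $j=0,1$;
* $y_\sigma=(y_w)_{w\in\sigma}$ is a frame for every simplex $\sigma$ of $L$.

A filling and a $B$-algebra map $\psi:C\to A$ give a simplicial map $L\to U_n(A)$. Hence
$$f_{\psi(b_0)}\simeq f_{\psi(b_1)}.\tag{3.2}$$

### 3.2. Making $K$ monic

For an $n\times q$ matrix $\sigma$ with $q+e\le n$, let $I(\sigma)$ be the ideal generated by the $q\times q$ minors of its first $q+e$ rows.

**Lemma 3.1.** *After applying an automorphism of $U_n(A)$, we may assume that $I(\sigma)$ contains a polynomial monic in $t$, for every simplex $\sigma$ of $K$.*

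*Proof.* Let $g$ be the upper unitriangular matrix whose entries $g_{ij}$, $i<j$, are new variables. We claim that $I(g\sigma)\subset A[g]$ has height at least $e+1$. It suffices to check this over each residue field of $A$, where $\sigma$ spans a subspace $P$ of dimension $q=|\sigma|$.

Sending $g$ to the kernel of its first $q+e$ rows is an orbit map onto an open cell of the Grassmannian of subspaces of codimension $q+e$. The subspaces that meet $P$ nontrivially form a closed subset, which is empty or of codimension $e+1$. Its preimage is the zero set of $I(g\sigma)$. This proves the claim.

The product of the finitely many ideals $I(g\sigma)$ thus has height greater than $\dim R$. Apply (F3) to one variable after another, with $t$ last. The resulting ideal of $R$ is the unit ideal. So the product contains a polynomial $F$ whose lexicographically leading coefficient is $1$.

For suitable exponents, Nagata's substitution
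$$g_{ij}\mapsto t^{M_{ij}},\qquad x_i\mapsto x_i+t^{M_i}\ \ (i<d),\qquad t\mapsto t$$
makes $F$ monic in $t$. This substitution restricts to an automorphism $\theta$ of $A$ and sends $g$ to an invertible matrix $\gamma$. The required automorphism is $v\mapsto\gamma\,\theta(v)$. ∎

We assume from now on that $K$ has this property.

### 3.3. General position on a plane

Let $\mathfrak p$ be a prime of $B$. Put $O=B_{\mathfrak p}$, with maximal ideal $\mathfrak m$ and residue field $k$, which may be finite. Let $\tau$ be a new variable and $X=\operatorname{Spec}k[t,\tau]$. Elements of $O[t,\tau]$ have values at the points of $X$.

**Lemma 3.2.** *Let $X^\circ\subset X$ be open. Let $W\subset X^\circ\times\mathbb A^N$ be closed, with all fibres over $X^\circ$ of codimension at least $2$. Then there is $u\in O[t,\tau]^N$ such that $(\xi,u(\xi))\in W$ for only finitely many closed points $\xi\in X^\circ$.*

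*The values of $u$ on a finite set $\Sigma$ of closed points of $X$ may be prescribed. Each $u_j$ may be taken monic in $\tau$, of degree exceeding any given bound depending on $u_1,\dots,u_{j-1}$.*

*Proof.* We have $\dim W\le N$. Discard the components of $W$ that lie over a single closed point, since they contribute only finitely many $\xi$.

The generic point of a remaining component lies over a non-maximal prime $\mathfrak q$ of $k[t,\tau]$. The polynomials that agree with the first coordinate on this component form a coset of $\mathfrak q$, or the empty set. If $u_1$ avoids these finitely many cosets modulo $\mathfrak m$, then the slice of $W$ on which the first coordinate equals $u_1$ has dimension at most $N-1$. After $N$ such steps we are left with a finite set.

It remains to avoid the cosets under the stated constraints. Take
$$u_1=u^0+G(t)t^a+H(\tau)\tau^b.$$
Here $u^0$ has the prescribed values, and $G\in O[t]$ and $H\in O[\tau]$ are monic and vanish on $\Sigma$. We also require the reduction of $G$ to lie in each of our primes $\mathfrak q$ with $\mathfrak q\cap k[t]\ne0$.

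Modulo such a prime, $\tau$ is transcendental over $k$. So every large $b$ avoids the corresponding cosets, whatever $a$ is. Fix a large $b$. Modulo each of the other primes, $t$ is transcendental, so every large $a$ avoids the remaining cosets. ∎

### 3.4. The local filling

Let $S\subset A$ be the multiplicative set of polynomials whose image in $k[t]$ is a nonzero constant. Put
$$\beta_0(\tau)=t+\tau^2,\qquad \beta_1(\tau)=t+\tau^2+\tau.$$
The term $\tau^2$ makes both polynomials monic in $\tau$.

**Proposition 3.3.** *There is a filling of $(\beta_0,\beta_1)$ over $A_S[\tau]$ with $y_w\equiv h(w)\pmod\tau$ for all $w$.*

*Proof.* We construct vectors $y_w\in O[t,\tau]^n$. On $\partial L$ they are prescribed. There they form frames and satisfy the congruence.

**Step 1: frames away from finitely many points of $X$.** Take any cylinder, and put $y_w=h(w)+\tau u_w$ for interior $w$. On the line $\tau=0$, every $y_\sigma$ is a frame.

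At a point with $\tau\neq0$, the interior columns of $y_\sigma$ can take arbitrary values, while its boundary columns are independent. So the values of $(u_w)$ for which $y_\sigma$ is dependent form a closed set of codimension at least $n-|\sigma|+1>2$.

By Lemma 3.2 we can choose the $u_w$ so that all $y_\sigma$ are independent outside a finite set $\Sigma\subset X$ of closed points. This set is disjoint from the line $\tau=0$.

**Step 2: solutions at the points of $\Sigma$.** We change the cylinder so that, for each $\xi\in\Sigma$, there are vectors $\eta_w(\xi)\in\kappa(\xi)^n$ that are independent on every simplex and equal $y_w(\xi)$ for $w\in\partial L$.

Fix $\xi$. Let $L'$ have vertices $(w,\eta)$, with $w$ a vertex of $L$ and $0\ne\eta\in\kappa(\xi)^n$. Vertices span a simplex of $L'$ if their first entries are distinct and span a simplex of $L$, and their second entries are independent. Embed $\partial L$ in $L'$ by $w\mapsto(w,y_w(\xi))$. The image is a full subcomplex.

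The preimage in $L'$ of a closed simplex $\sigma$ of $L$ is $Y_{|\sigma|}(\kappa(\xi)^n)$. By (2.2) it is $(|\sigma|-2)$-connected. So the embedding of $\partial L$ extends, one simplex at a time, to a continuous map $L\to L'$ carrying each closed simplex into its preimage. A finite subcomplex of $L'$ containing the image is again a cylinder.

Pull back the vectors $y_w$ to this cylinder. The conclusion of Step 1 still holds, with the same $\Sigma$. The second entries of the vertices give a solution at $\xi$, and solutions already found at other points pull back. Repeat this for each $\xi\in\Sigma$, and call the final cylinder $L$.

**Step 3: correcting the vectors on $\Sigma$ and at $\tau=\infty$.** Let $\Lambda$ be the localisation of $O[t,\tau]$ at the polynomials monic in $\tau$. Call a simplex $\sigma$ *tame* if $I(y_\sigma)$ contains such a polynomial. Equivalently, the first $|\sigma|+e$ rows of $y_\sigma$ form a frame over $\Lambda$. The empty simplex is tame. The simplices of $\partial L$ are tame by Lemma 3.1 and the choice of $\beta_0,\beta_1$.

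We modify the interior vectors one at a time, keeping all $y_\sigma$ independent on $X\setminus\Sigma$. We also maintain that a simplex is tame if all of its interior vertices have been treated.

Let $w$ be the next vertex. Let $\rho$ range over the simplices of $\operatorname{Lk}w$, including the empty one, all of whose interior vertices have been treated. Put $m=|\rho|+e+1$, which is at most $n$ by (3.1). Since $\rho$ is tame, row $m$ of $y_\rho$ is a $\Lambda$-linear combination of the earlier rows. So there is a linear form
$$\varphi_\rho(z)=z_m+\sum_{i<m}\lambda_iz_i,\qquad\lambda_i\in\Lambda,$$
vanishing on the columns of $y_\rho$. If $\varphi_\rho(z)$ is a unit, then the first $m$ rows of $(y_\rho,z)$ form a frame over $\Lambda$.

Apply Lemma 3.2 to the set of pairs $(\xi,z)\in(X\setminus\Sigma)\times\mathbb A^n$ such that $z$ lies in the span of $y_\sigma(\xi)$ for some $\sigma\ni w$. By (3.1), its fibres have codimension at least $e\ge2$. We obtain $z\in O[t,\tau]^n$ such that:

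1. $z(\xi)=\eta_w(\xi)-y_w(\xi)$ for $\xi\in\Sigma$;
2. for all $\sigma\ni w$, the vectors $(y_\sigma,z)$ are independent on $X\setminus\Sigma$, except on a finite set $\Sigma'\subset X\setminus\Sigma$;
3. each $\varphi_\rho(z)$ is a quotient of two polynomials monic in $\tau$.

Property 3 holds because each $z_m$ can be taken monic of large degree compared with $z_1,\dots,z_{m-1}$.

Choose $c\in\tau O[t,\tau]$ with value $1$ on $\Sigma$ and value $0$ on $\Sigma'$. Take it monic in $\tau$, of degree so large that each $\varphi_\rho(y_w)+c\,\varphi_\rho(z)$ is again a quotient of monic polynomials. Replace $y_w$ by $y_w+cz$.

The new vector has the same reduction modulo $\tau$, and has the value $\eta_w(\xi)$ at each $\xi\in\Sigma$. Each simplex $\rho\cup w$ is now tame. Independence on $X\setminus\Sigma$ is preserved: on $\Sigma'$ nothing has changed, and elsewhere property 2 applies.

**Step 4: conclusion.** When all interior vertices have been treated, every simplex is tame and every $y_\sigma$ is a frame over $k[t,\tau]$. Let $M$ be the quotient of $O[t,\tau]$ by the maximal minors of $y_\sigma$. By tameness, $M$ is a finite $O[t]$-module. Also $M=\mathfrak mM$. By Nakayama's lemma, $M$ is killed by an element of $1+\mathfrak m[t]$. Such an element is invertible in $A_S$. So $y_\sigma$ is a frame over $A_S[\tau]$. ∎

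**Corollary 3.4.** *For some $s\in S$, the pair $(\beta_0(s\tau),\beta_1(s\tau))$ has a filling over $A[\tau]$.*

*Proof.* Choose $s_1\in S$ such that each $y_w(s_1\tau)$ has a preimage $y'_w\in A[\tau]^n$ with constant term $h(w)$. On $\partial L$, take the preimages $v(\beta_j(s_1\tau))$.

Every $y'_\sigma$ becomes a frame over $A_S[\tau]$. So there is $s_2\in S$ that lies in the ideal of maximal minors of $y'_\sigma$ for every $\sigma$. The ideal of maximal minors of $y'_\sigma(s_2\tau)$ still contains $s_2$. Modulo $s_2$, this matrix is the frame $h(\sigma)$. Hence that ideal is the unit ideal, and we may take $s=s_1s_2$. ∎

### 3.5. End of the proof

The set
$$\mathfrak a=\{r\in B:\ f_b\simeq f_{b+rc}\text{ for all }b,c\in A\}$$
is an ideal of $B$, and $f_b\simeq f_{b'}$ whenever $b\equiv b'\pmod{\mathfrak aA}$. We must show that $\mathfrak a=B$.

Suppose not, and let $\mathfrak p$ be a prime *minimal* over $\mathfrak a$. Take $s$ as in Corollary 3.4. The maximal ideal of $O/\mathfrak aO$ is nilpotent, so $s$ is a unit of $(O/\mathfrak aO)[t]$. Hence there are $s'\in A$ and $r\in B\setminus\mathfrak p$ with
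$$ss'\equiv r\pmod{\mathfrak aA}.$$
Substituting $s'\tau$ for $\tau$ gives a filling of $(\beta_0(ss'\tau),\beta_1(ss'\tau))$ over $A[\tau]$.

Given $b,c\in A$, define a $B$-algebra map $\psi:A[\tau]\to A$ by
$$t\mapsto b-r^2c^2,\qquad\tau\mapsto c.$$
Modulo $\mathfrak aA$, it sends $ss'$ to $r$. So it sends $\beta_0(ss'\tau)$ to $b$ and $\beta_1(ss'\tau)$ to $b+rc$, modulo $\mathfrak aA$. By (3.2), $f_b\simeq f_{b+rc}$. Thus $r\in\mathfrak a\subset\mathfrak p$, a contradiction.

Therefore $\mathfrak a=B$ and $f_t\simeq f_0$. This proves Theorem A. ∎

## 4. Proof of Theorem B

The idea of covering Volodin's complex by subcomplexes indexed by coloured frames is Suslin's [S82]. His theorem assumes a bound on the stable rank, so we give a full argument. Write $V_N=V_N(A)$ and $[N]=\{1,\dots,N\}$, and let $\epsilon_1,\dots,\epsilon_N$ be the standard basis. Left translations and conjugations by permutation matrices are automorphisms of $V_N$.

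For $I\subset[N]$, let $F_I$ be the full subcomplex on the matrices that fix $\epsilon_i$ for all $i\in I$. Deleting the rows and columns in $I$ is a homomorphism on these matrices. The preimage of a triangular subgroup lies in a triangular subgroup, as one sees by ordering $I$ first. This gives the following fact.

**(V)** *A finite set of vertices of $F_I$ is a simplex if and only if its image in $V_{[N]\setminus I}$ is a simplex. In particular, the block inclusion $V_{[N]\setminus I}\to F_I$ is a homotopy equivalence. The same holds for the matrices whose rows in $I$ are standard.*

In this section, homology has coefficients in an arbitrary local system on the ambient complex.

**Lemma 4.1.** *For $l\in I$, the map $H_*(V_N,F_l)\to H_*(V_N,\bigcup_{k\in I}F_k)$ is injective.*

*Proof.* Add one index at a time. Let $D=\bigcup_{k\in I'}F_k$, where $l\in I'$, and let $j\notin I'$. By excision and the exact sequence of the triple $(V_N,D\cup F_j,D)$, it suffices to show that
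$$H_*(F_j,F_j\cap D)\to H_*(V_N,D)$$
is zero.

For a vertex $g$ of $F_j$, let $\bar g$ be obtained by replacing row $j$ by the standard row. Let $x=1+E_{jl}$ and $y=1+E_{lj}$, where $E_{ab}$ are the matrix units. Let $w$ be the matrix of the transposition $(j\,l)$. Define
$$\theta_0(g)=g,\quad\theta_1(g)=x\bar gx^{-1},\quad\theta_2(g)=x\bar gx^{-1}y,\quad\theta_3(g)=yw\bar gw^{-1}.$$
These are simplicial maps $F_j\to V_N$, and consecutive ones are contiguous:

* The matrices $\theta_0(g)$ and $\theta_1(g)$ fix $\epsilon_j$ and agree modulo $\epsilon_j$. Apply (V).
* Let $T$ be the triangular subgroup for an ordering of $[N]\setminus\{j\}$. For $1+\nu\in T$, the matrix $x\nu x^{-1}$ is obtained from $\nu$ by copying row $l$ into row $j$. So $xTx^{-1}$ and $y$ lie in the triangular subgroup for the ordering in which $j$ is inserted directly after $l$. This handles $\theta_1,\theta_2$.
* The matrices $y^{-1}x$ and $w$ agree on $\epsilon_k$ for all $k\ne j$. So $y^{-1}\theta_2(g)$ and $y^{-1}\theta_3(g)$ both have standard row $l$, and they have the same submatrix on $[N]\setminus\{l\}$. Apply the row version of (V).

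Each $\theta_i$ maps $F_j\cap F_k$ into the full subcomplex $F_k$, for every $k\ne j$. For $k=l$ this uses $y\epsilon_l=\epsilon_l$. So the resulting homotopies keep $F_j\cap D$ inside $D$. Finally, $\theta_3$ maps all of $F_j$ into $F_l\subset D$. ∎

**Lemma 4.2.** *Let $s\ge0$ and $N\ge s+e+2$. Let $Y\subset Y_N(A^N)$ consist of the simplices of dimension at most $s+1$ whose vectors extend to a basis. Then $Y$ is $s$-connected.*

*Proof.* By Theorem A and Lemmas 2.2 and 2.3, the $(s+1)$-skeleton of $Y_N(A^N)$ is $s$-connected. By (F2), $Y$ contains the $s$-skeleton. So it suffices to contract in $Y$ the boundary of each simplex with $r=s+2$ vertices. We use a trick from [Sch, §3].

After a change of basis, the vectors of the simplex are $\epsilon_1,\dots,\epsilon_{r-1}$ and $u=u_r\epsilon_r+\dots+u_N\epsilon_N$. Choose $b$ with $bu_r\equiv1$ modulo $(u_{r+1},\dots,u_N)$, and put
$$z=\epsilon_r-b(\epsilon_1+\dots+\epsilon_{r-1}).$$
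Replacing any one of the $r$ vectors by $z$ gives part of a basis. This is clear if we replace $u$. If we replace $\epsilon_i$, then modulo the other vectors $u$ has coordinates $(bu_r,u_{r+1},\dots,u_N)$. This is a column of an elementary matrix. So $z$, with an unused colour, cones off the boundary in $Y$. ∎

**Proposition 4.3.** *$H_s(V_N,V_{N-1})=0$ for $N\ge s+e+2$, for every local system on $V_N$.*

*Proof.* For $s=0$, (F2) gives $GL_N=GL_{N-1}E_N$, so $V_{N-1}$ meets every component of $V_N$. Let $s\ge1$, and assume the result in lower degrees.

Take $Y$ as in Lemma 4.2. For a simplex $\rho$ of $Y$, let $V(\rho)$ be the full subcomplex on the matrices $g$ with $g\epsilon_i=x$ for all $(i,x)\in\rho$. It is a left translate of $F_I$, where $I$ is the set of colours of $\rho$. By (V) and induction,
$$H_j(V_N,V(\rho))=0\qquad\text{if } j<s\text{ and }j+\dim\rho\le s.\tag{4.1}$$

Put $D(\rho)=\bigcup_{v\in\rho}V(v)$. For a subcomplex $Y'\subset Y$, let $C(Y')$ be the total complex of the Mayer–Vietoris double complex
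$$C_{a,j}=\bigoplus_{\rho\in Y',\ \dim\rho=a}C_j(V_N,V(\rho)).$$
For a closed simplex $\bar\rho$, the homology of $C(\bar\rho)$ is $H_*(V_N,D(\rho))$. We compute $H_sC(Y)$ in two ways.

*First computation.* We have $C(Y)=C''/C'$, where $C'$ is built from the complexes $C_*(V(\rho))$ and $C''=C_*(Y)\otimes C_*(V_N)$. Both are augmented over $C_*(V_N)$.

Every triangular subgroup fixes some $\epsilon_i$, so the matrices in any simplex of $V_N$ have a column in common. The $\rho$ for which $V(\rho)$ contains a given simplex therefore form the $(s+1)$-skeleton of a nonempty simplex. This skeleton is $s$-connected, and so is $Y$. Hence both augmentations are isomorphisms on $H_j$ for $j\le s$. It follows that
$$H_sC(Y)=0.$$

*Second computation.* By (4.1), $H_j(V_N,D(\rho))=0$ for $j<s$, and $M(\rho)=H_s(V_N,D(\rho))$ is generated by the images of the groups $M(v)$, $v\in\rho$.

For an edge $\{v,v'\}$, induction and (V) give
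$$H_{s-1}\big(V(v),V(\{v,v'\})\big)\cong H_{s-1}(V_{N-1},V_{N-2})=0.$$
So $H_s(V_N,V(\{v,v'\}))$ maps onto both $M(v)$ and $M(v')$. These two groups therefore have the same image in $M(\rho)$, whenever $v,v'\in\rho$. Thus each map $M(v)\to M(\rho)$ is onto. It is injective by Lemma 4.1.

Consequently $\rho\mapsto M(\rho)$ is a local system on $Y$. It is constant because $Y$ is simply connected. Now $C(Y)$ is the homotopy colimit of the complexes $C(\bar\rho)$ over the face poset of $Y$, since the simplices containing a given simplex form a contractible poset. These complexes have no homology below degree $s$. Hence, for any vertex $v$,
$$H_sC(Y)=\operatorname{colim}_\rho M(\rho)=M(v).$$

Taking $v=(N,\epsilon_N)$ gives $H_s(V_N,V_{N-1})=M(v)=0$. ∎

*Proof of Theorem B.* It suffices to show that $(V_{n+1},V_n)$ is $s$-connected for $0\le s\le n-e-1$. By Proposition 4.3, the universal cover of each component of $V_{n+1}$ has no homology in degrees $\le s$ relative to the preimage of $V_n$. This proves the assertion for $s\le1$.

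If $s\ge2$, that preimage is connected and has $H_1=0$. Its fundamental group is a subgroup of $K_{2,n}(A)$, which is abelian by (F5). So the preimage is simply connected, and the relative Hurewicz theorem finishes the proof. ∎

## 5. Proofs of Theorem C and Corollary D

*Proof of Theorem C.* We compare fibrations, as in [S82]. Let $n\ge\max(2i+1,i+e+1)$.

Let $W_n$ be the simplicial set of tuples of elements of $E_n(A)$ that span a simplex of $V_n$. It is homotopy equivalent to the identity component of $V_n$. The group $E_n$ acts freely on it, with quotient $X_n$. Put $P=W_\infty/E_n$.

By §4, the pair $(W_\infty,W_n)$ is $i$-connected, and hence so is $(P,X_n)$. By (F4), $H_j(X_\infty,X_n)=0$ for $j\le i+1$. Therefore the map $P\to X_\infty$ has no relative homology in degrees $\le i+1$. There is a relative spectral sequence
$$H_a(E_\infty,E_n;H_b(W_\infty))\ \Rightarrow\ H_{a+b}(X_\infty,P).$$

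The action of $E_\infty$ on $H_*(W_\infty)$ is trivial. Indeed, by (V), left multiplication on $V_m$ by an elementary matrix in position $(j,m+1)$ or $(m+1,j)$, $j\le m$, is contiguous to the inclusion. These matrices generate $E_{m+1}$, and $m$ may be taken arbitrarily large.

Since $W_\infty$ is connected, the first nonzero group $H_a(E_\infty,E_n;\mathbb Z)$ survives in the spectral sequence. Hence
$$H_j(E_\infty,E_n;\mathbb Z)=0\qquad\text{for }j\le i+1.$$
This proves the theorem for $G=E$. It also shows that the map of simply connected spaces $BE_n^+\to BE_\infty^+$ is $(i+1)$-connected.

For $G=GL$ or $SL$, these spaces are the universal covers of $BG_n^+$ and $BG_\infty^+$. The map $G_n/E_n\to G_\infty/E_\infty$ is bijective by Theorem B in degree 1. So $BG_n^+\to BG_\infty^+$ is also $(i+1)$-connected, and it induces an isomorphism on $H_i$. ∎

*Proof of Corollary D.* By (F6), the map $BGL_\infty(R)^+\to BGL_\infty(A)^+$ is a homotopy equivalence. Since $A^\times=R^\times$, so are the induced maps on the covers corresponding to $SL$ and $E$. Now apply Theorems B and C to both $A$ and $R$. ∎
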